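\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,urlcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Oh}{\widehat{\mathcal{O}}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bn}{\mathbf{n}}
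\newcommand{\bd}{\mathbf{d}}
\newcommand{\fin}{\mathrm{fin}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\sm}{\mathrm{Small}}
\newcommand{\du}{\mathrm{Dual}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Res}{\operatorname*{Res}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lle}{\preccurlyeq}

\begin{document}

\title[Central $L$-values for $\GL(n+1)\times\GL(n)$]{Second Moment of Central $L$-values for $\GL(n+1)\times\GL(n)$ and Subconvexity in the Level Aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\sigma$ be a cuspidal representation of $\GL(n)$ over a number field, of conductor $N$. Using a relative trace formula, we show that the second moment of $L(1/2,\pi\times\sigma)$ over the cusp forms $\pi$ on $\GL(n+1)$ of level $M$ coprime to $N$ is $O((M^n+N^n)^{1+\eps})$. This gives level aspect subconvexity in every rank for $N^{1-1/n+\delta}\leq M\leq N^{1+1/n-\delta}$, with exponent $n/(4n+2)$ when $M\asymp N$. We also prove subconvexity when $\pi$ and $\sigma$ have the same prime conductor and generic central characters, and we give applications to standard $L$-functions.
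\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A relative trace formula expresses an average of central $L$-values as a sum of orbital integrals. The regular ones become scarce when the level of the family is large compared with the conductor of the fixed form, and this was turned into hybrid subconvexity in \cite{MR12} and \cite{FW09}. Yang \cite{Yan23c} treated $\GL(2)\times\GL(1)$ over a number field. For bounded spectral parameters, he bounds the second moment of $L(1/2,\pi\times\chi)$ over $\pi$ of level $M$ by $(M+N)^{1+\eps}$, where $N$ is the conductor of $\chi$. This yields the Weyl exponent when $M$ and $N$ are coprime and comparable. He proposed extending the method to Rankin--Selberg $L$-functions of higher rank in the level aspect. In this article we do so for $\GL(n+1)\times\GL(n)$ and every $n$.

Fix a number field $F$, an integer $n\geq 2$ and $T\geq 1$. Every automorphic representation below is assumed to have infinitesimal character of size at most $T$ at the archimedean places. Implied constants may depend on $F$, $n$, $T$ and $\eps$. We do not assume temperedness.

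\subsection{Hybrid Second Moment in Higher Rank}
We begin with a mean value estimate that is uniform in both conductors.

\begin{thmx}\label{A}
Let $\sigma$ be a unitary cuspidal representation of $\GL(n)/F$ whose conductor $\fN$ has norm $N>1$. Let $\fM$ be an integral ideal of norm $M$ coprime to $\fN$, and let $\omega$ be a unitary Hecke character. Let $\mathcal{A}_0(\fM,\omega)$ be the set of cuspidal representations of $\GL(n+1)/F$ with central character $\omega$ and conductor dividing $\fM$. Then
\begin{equation}\label{1.1}
\sum_{\pi\in\mathcal{A}_0(\fM,\omega)}|L(1/2,\pi\times\sigma)|^2\ll (MN)^{\eps}(M^n+N^n).
\end{equation}
\end{thmx}

The congruence subgroup defining the family has index $M^{n+o(1)}$, so \eqref{1.1} has the strength of the Lindel\"of hypothesis on average as long as $N\leq M$. Estimates with the main term $M^n$ appear in \cite{Yan23d}, where $\sigma$ is fixed. Level aspect subconvexity comes entirely from the dependence on $N$.

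\subsection{Subconvex Bounds in the Level Aspect}
The bound that \eqref{1.1} gives for a single term also holds for Eisenstein series.

\begin{thmx}\label{B}
Let $\sigma$ be as in Theorem \ref{A}. Let $\pi=\pi_1\boxplus\cdots\boxplus\pi_r$ be a representation of $\GL(n+1)/F$ with unitary cuspidal $\pi_j$, whose conductor $\fM$ has norm $M$ and is coprime to $\fN$. Then
\begin{equation}\label{1.2}
L(1/2,\pi\times\sigma)\ll (M+N)^{\frac n2+\eps}.
\end{equation}
The conductor is $C(\pi\times\sigma)\asymp M^nN^{n+1}$. Thus \eqref{1.2} is subconvex if $N^{1-\frac1n+\delta}\leq M\leq N^{1+\frac1n-\delta}$ for a fixed $\delta>0$, and for $M\asymp N$ it reads
\[
L(1/2,\pi\times\sigma)\ll C(\pi\times\sigma)^{\frac14-\frac1{8n+4}+\eps}.
\]
\end{thmx}

For $n=1$ the last exponent is the Weyl exponent $1/6$ of \cite{Yan23c}. For $n=2$, $F=\mathbb{Q}$ and distinct primes $M$, $N$, Kumar, Munshi and Singh \cite{KMS24} used the delta method to prove
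\[
L(1/2,\pi\times\sigma)\ll C(\pi\times\sigma)^{\frac14+\eps}\big(M^{\frac14}N^{-\frac38}+M^{-\frac14}N^{\frac18}\big).
\]
Theorem \ref{B} replaces the factor in parentheses by its square.

In arbitrary rank, subconvexity was established by Nelson \cite{Nel23,Nel21} and developed in \cite{Mar23,HN23,HN25,Yan23d}. These results require all local parameters of the $L$-function to be comparably large at the places that vary; see \cite[\S1.4]{HN23} on this restriction. They do not cover newforms of prime conductor, for which the conductor drops. The saving in the exponent of the conductor has order $n^{-5}$ in \cite{Nel21} and order $n^{-3}$ in the tempered case of \cite{Yan23d}. In the different regime of Theorem \ref{B} it has order $n^{-1}$.

We can also take the two levels equal.

\begin{thmx}\label{C}
There is $\delta_n>0$ with the following property. Let $\pi$ and $\sigma$ be unitary cuspidal representations of $\GL(n+1)/F$ and $\GL(n)/F$ with the same prime conductor $\fq$, of norm $q$. Suppose that their central characters $\omega$ and $\omega_\sigma$, and also $\omega\omega_\sigma$, are ramified at $\fq$. Then $C(\pi\times\sigma)\asymp q^{2n}$ and
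\[
L(1/2,\pi\times\sigma)\ll q^{\frac n2-\delta_n}.
\]
\end{thmx}

In all these statements both levels grow. Our method does not give subconvexity when one level is fixed.

\subsection{Applications to Standard $L$-functions and Twists}
Taking for $\pi$ a sum of copies of one representation gives the following.

\begin{cor}\label{cor1}
Let $\sigma$ be as in Theorem \ref{A}, and let $m\mid n+1$. Let $\tau$ be a unitary cuspidal representation of $\GL(m)/F$ whose conductor has norm $Q$ and is coprime to $\fN$. Then
\[
L(1/2,\tau\times\sigma)\ll (QN)^{\eps}\big(Q^{\frac n2}+N^{\frac{mn}{2n+2}}\big).
\]
For $m=1$ this bound for the standard $L$-function of $\sigma\otimes\tau$ is subconvex when $N^{\frac{n-1}{n+1}+\delta}\leq Q^n\leq N^{1-\delta}$.
\end{cor}

As in \cite{Yan23c}, a character that factors can be shared between the two representations.

\begin{cor}\label{cor2}
Let $F=\mathbb{Q}$. Fix a unitary cuspidal $\sigma$ on $\GL(n)$ and an isobaric sum $\pi$ of unitary cuspidal representations on $\GL(n+1)$, with coprime conductors. Let $\chi$ be a primitive character to a squarefree modulus $q$ which is coprime to these conductors and has no prime factor above $q^{\rho}$. Then
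\[
L(1/2,\pi\times\sigma\otimes\chi)\ll_{\pi,\sigma} q^{\frac{n(n+1)}4-\frac{n(n+1)}{8n+4}+n^2\rho+\eps},\qquad
L(1/2,\sigma\otimes\chi)\ll_\sigma q^{\frac n4-\frac{n}{8n+4}+n\rho+\eps}.
\]
\end{cor}

\subsection{Discussion of the Proofs}
Let $G=\GL(n+1)$ and $H=\GL(n)$. We integrate an automorphic kernel of level $\fM$ over two copies of a translate of $H(F)\backslash H(\A)$, against a cusp form $\varphi'\in\sigma$. Instead of regularizing as in \cite{Yan23a}, we restrict to $|\det h|\asymp 1/X$. The resulting integral $J(f,X)$ converges and is nonnegative.

\subsubsection{The spectral side: a lower bound}
By Bessel's inequality, $J(f,X)$ dominates the second moment of the part of $L(1/2,\pi\times\sigma)$ of length $X$. This holds for cuspidal and for Eisenstein $\pi$. The functional equation reduces us to $X\leq (M^nN^{n+1})^{1/2+\eps}$.

\subsubsection{The geometric side: an upper bound}
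We split $J=J_{\sm}+J_{\du}+J_{\Reg}$ and show that, up to factors $(MNX)^{\eps}$,
\[
J_{\sm}\ll M^n,\qquad J_{\du}\ll X/N,\qquad J_{\Reg}\ll N^n+M^{\frac n2}N^{\frac{n-1}2}.
\]

\subsubsection{Some remarks}
For $n=1$ the form $\varphi'$ is a character, so $|\varphi'|$ is constant and it suffices to count rational points. For $n\geq2$ the mass of $\varphi'$ might sit where the count is largest, and we have no sharp pointwise count. Two observations overcome this. First, $|\varphi'|$ is constant along the center of $H$. Averaged over the center, the count becomes the equation $cr+ab=1$ in vectors $c,r$ and scalars $a,b$, to which the divisor bound applies. (The center of $H$ also plays a role in the volume bound of \cite{Nel23}.) Second, the Rankin--Selberg integral for $\sigma\times\widetilde\sigma$ controls the \emph{square} of the number of lattice points in a ball, on average against $|\varphi'|^2$. This handles all the cusps at once.

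For Theorem \ref{C} the absolute value of the kernel only gives convexity. There we amplify, and obtain cancellation from Weil's bound, as is done for $n=1$ in \cite{Byk96,Yan23b}.

\subsection{Outline of the Paper}
The test data are chosen in \S\ref{sec2}, and the trace formula is set up in \S\ref{sec3}. The spectral side is treated in \S\ref{sec4}. The weighted lattice point counts of \S\ref{sec5} are applied to the geometric side in \S\ref{sec6} and \S\ref{sec7} for coprime levels, and in \S\ref{sec8} for equal levels. The main results are deduced in \S\ref{sec9}.

\subsection{Notation}
\subsubsection{Fields}
Write $\A=F_\infty\times\A_{\fin}$, $\Oh=\prod_{v<\infty}\mathcal{O}_v$, and $N_F$ for the norm of ideals. At a finite place, $\varpi$ is a uniformizer and $q_v$ is the size of the residue field. Let $|\cdot|$ be the idele norm. On vectors over $F_\infty$ let $|\cdot|_\infty$ be the standard Euclidean norm. Let $\psi$ be the standard character of $F\backslash\A$. Fix finite ideles $\bd$ and $\bn$ generating the different and $\fN$. Then $\psi_{\fN}(x)=\psi(x/\bd\bn)$ is a primitive character of $\Oh/\fN\Oh=\mathcal{O}_F/\fN$. Let $S$ consist of the archimedean places and those dividing $\bd\fM\fN$.

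\subsubsection{Groups}
Embed $H$ in the upper left corner of $G$. Put $[H]=H(F)\backslash H(\A)$, and similarly $[G]$. Let $e\in F^{n+1}$ and $\eta\in F^n$ be the rows $(0,\dots,0,1)$. For a column $y$ let $u(y)=\left(\begin{smallmatrix}I_n&y\\&1\end{smallmatrix}\right)$. These matrices form a group $U$, and $P=HU$ is the stabilizer of $e$. Let $U_m$ be the upper unipotent subgroup of $\GL(m)$. Put $K'=H(\Oh)$, let $K'(\fN)$ be its principal congruence subgroup, and let
\[
K_0(\fM)=\{k\in G(\Oh):\ ek\equiv(0,\dots,0,*)\bmod\fM\}.
\]
The groups $G(\Oh)$, $K'$ and $\Oh^n$ have volume $1$. We set $V_{\fM}=\Vol(K_0(\fM))^{-1}\ll M^{n+\eps}$.

\subsubsection{Other conventions}
We write $A\lle B$ for $A\ll(MN)^{\eps}B$. In particular $O(1)^{|S|}\lle1$. The value of $\eps$ may change from line to line. The letter $\cD$ denotes a fixed element of the universal enveloping algebra at infinity.

\section{Choice of the Test Data}\label{sec2}
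In this section $\pi$ and $\sigma$ are as in one of Theorems \ref{A}, \ref{B}, \ref{C}. For Theorem \ref{C} we put $\fM=\fN=\fq$.

\subsection{Known Results}
We use the following facts.

\subsubsection{Local parameters}\label{ram}
If $\tau$ is unitary cuspidal on $\GL(m)$, the inverse roots of $L(s,\tau_v)$ have absolute value at most $q_v^{\theta_m}$, where $\theta_m=\frac12-\frac1{m^2+1}$ \cite{LRS99,MS04}.

\subsubsection{Rankin--Selberg $L$-functions}\label{conv}
Let $\tau,\tau'$ be unitary cuspidal, of rank at most $n+1$ and conductor dividing $\fM\fN$. The function $L(s,\tau\times\tau')$ satisfies the usual functional equation. It is entire, with polynomial growth in $MN(2+|s|)$ on vertical strips, unless $\tau|\cdot|^{t}\simeq\widetilde\tau'$ for some $t\in i\mathbb{R}$. For $\Re s\geq1$ one has
\[
L(s,\tau\times\tau')\lle(2+|s|)^{\eps},
\]
with an extra factor $1+|s-1-t|^{-1}$ in the exceptional case \cite{Li10}; see also \cite[\S3]{HT25}. The same bound holds for $L^S$, since the inverse local factors are bounded on $\Re s\geq1$.

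\subsubsection{Newvectors}\label{newv}
Let $\tau_v$ be a generic irreducible representation of $\GL(m,F_v)$ with $v<\infty$, and suppose that $\psi_v$ is unramified. Its conductor is the largest ideal $\fa$ such that $\tau_v$ has a nonzero vector fixed by all $k\in\GL(m,\mathcal{O}_v)$ with last row $\equiv(0,\dots,0,1)\bmod\fa$ \cite{JPSS81}. Normalized by $W(1)=1$, this newvector satisfies
\begin{equation}\label{shintani}
W(\varpi^\mu)=\delta_m^{1/2}(\varpi^\mu)\,s_\mu(\alpha),\qquad \varpi^\mu=\diag(\varpi^{\mu_1},\dots,\varpi^{\mu_{m-1}},1),
\end{equation}
if $\mu_1\geq\dots\geq\mu_{m-1}\geq0$, and $W(\varpi^\mu)=0$ otherwise \cite{Miy14,Mat13}. Here $\delta_m$ is the modulus character, $s_\mu$ is the Schur polynomial, and $\alpha$ lists the inverse roots of $L(s,\tau_v)$. There are at most $m-1$ of them if $\tau_v$ is ramified.

At places dividing the different we pass to $\psi_v(\bd_v^{-1}\cdot)$ by left translation by $\diag(\bd_v^{m-1},\dots,\bd_v,1)$. This multiplies norms by constants, and the zeta integrals below by $cD_0^{s}$, where $|c|$ and $D_0$ depend only on $F$ and $n$.

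\subsubsection{Norms}
For generic unitary $\tau_v$, the norm defined by
\[
\|W\|^2=\int_{U_{m-1}(F_v)\backslash\GL(m-1,F_v)}|W(h)|^2dh
\]
is invariant under $\GL(m,F_v)$ \cite{Ber84,Bar03}. By \S\ref{ram} and \eqref{shintani}, it is $O(1)$ for the newvectors that occur here.

Let $\tau=\tau_1\boxplus\dots\boxplus\tau_r$ with pairwise nonisomorphic unitary cuspidal $\tau_j$, realized by cusp forms or by Eisenstein series. For $\varphi\in\tau$ let $\|\varphi\|$ be the Petersson norm if $r=1$, and the norm of the inducing vector otherwise. Suppose that $\varphi$ has Whittaker function $\otimes W_v$, with $W_v$ normalized spherical outside $S$. Then
\begin{equation}\label{norm}
\|\varphi\|^2=c_S\prod_j\Res_{s=1}L^S(s,\tau_j\times\widetilde\tau_j)\prod_{j<k}|L^S(1,\tau_j\times\widetilde\tau_k)|^2\prod_{v\in S}\|W_v\|^2,
\end{equation}
where $\log c_S\ll|S|$; see \cite[Appendix A]{FLO12} and \cite[Lemma 4.1]{JN21}.

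\subsection{Archimedean Places}
\begin{lemma}\label{kir}
Let $m\geq2$, and let $\tau$ be a generic irreducible unitary representation of $\GL(m,F_\infty)$ with bounded infinitesimal character. Fix $\beta\in C_c^\infty(\GL(m-1,F_\infty))$. There is a smooth $W$ in the $\psi$-Whittaker model of $\tau$ such that
\[
W(h)=\int_{U_{m-1}(F_\infty)}\overline\psi(x)\beta(xh)\,dx\qquad(h\in\GL(m-1,F_\infty)),
\]
and $\|\cD W\|\ll1$ for every fixed $\cD$, uniformly in $\tau$.
\end{lemma}
\begin{proof}
The existence of $W$ is proved in \cite{Jac10,Kem15}. The bound is also known (cf. \cite{Jac10} and \cite[Part 3]{Nel21}); we recall the reason. Let $\mathfrak{g},\mathfrak{u},\mathfrak{h}$ be the complexified Lie algebras of $\GL(m)$, $U_m$, $\GL(m-1)$ over $F_\infty$, and let $\mathfrak{z}$ be the center of $\mathcal{U}(\mathfrak{g})$. Then
\[
\mathcal{U}(\mathfrak{g})=\sum_{Y\in\mathfrak{u}}(Y-d\psi(Y))\,\mathcal{U}(\mathfrak{g})+\mathcal{U}(\mathfrak{h})\mathfrak{z}.
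\]
Indeed, for the Kazhdan filtration, the graded quotient by the first summand is the ring of functions on Hessenberg matrices with a prescribed nonzero off-diagonal. The entries of such a matrix are polynomials in its upper left block and in the coefficients of its characteristic polynomial.

Apply this decomposition to $(\cD W)(h)=((\mathrm{Ad}(h)\cD)\tau(h)W)(1)$. The first summand contributes nothing, and $\mathfrak{z}$ acts by bounded scalars. Hence, on $\GL(m-1,F_\infty)$, the function $\cD W$ is bounded and is supported in a fixed compact set modulo $U_{m-1}(F_\infty)$.
\end{proof}

Apply the lemma to $\sigma_\infty$ and $\overline\psi$, with a fixed $\beta$ for which the resulting vector has $W'_\infty(1)=1$. By the Sobolev inequality and the invariance of the norm, the first derivatives of $W_\infty'$ are uniformly bounded near $1$. We can therefore fix $\beta\geq0$ on $H(F_\infty)$, of integral $1$ and independent of $\sigma$, such that
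\[
Z_\infty(s)=\int_{H(F_\infty)}\beta(h)W'_\infty(h)|\det h|^{s-\frac12}dh
\]
satisfies $|Z_\infty(1/2)-1|\leq1/2$. Let $W_\infty$ be the vector in $\pi_\infty$ attached to this $\beta$. Then $Z_\infty(s)$ is the Rankin--Selberg integral of $W_\infty$ and $W'_\infty$, and it does not depend on $\pi$.

When the $\pi_j$ are pairwise nonisomorphic, let $\varphi_\pi\in\pi$ be the form whose Whittaker function is the product of $W_\infty$ and the newvectors. Define $\varphi'_{\new}\in\sigma$ in the same way from $W_\infty'$.

\subsection{Finite Places}
Call a vector in $(\mathcal{O}_F/\fN)^n$ primitive if its entries generate the unit ideal. The group $K'$ permutes the primitive vectors transitively. There are $N^n/c_{\fN}$ of them, where $c_{\fN}=\prod_{v\mid\fN}(1-q_v^{-n})^{-1}\asymp1$. For a primitive row $\xi$ put $\varphi'_\xi=\sigma(k^{-1})\varphi'_{\new}$, where $k\in K'$ and $\eta k\equiv\xi$. For all other rows put $\varphi'_\xi=0$. For a column $x$ modulo $\fN$ put
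\[
\widehat\varphi'_x=\sum_{\xi\bmod\fN}\psi_{\fN}(-\xi x)\,\varphi'_\xi.
\]
These vectors are pure tensors fixed by $K'(\fN)$. Our test vector and our translate are
\[
\varphi'=\widehat\varphi'_{\eta^t},\qquad \iota=u(\eta^t/\bn)\in G(\A_{\fin}).
\]
Part (d) of the next lemma is a form of the test vector of \cite{BKL20}. The use of a single unipotent translate appears in Nelson's contribution to \cite{FP26}.

\begin{lemma}\label{test}
\begin{enumerate}
\item[(a)] We have $\sigma(k)\widehat\varphi'_x=\widehat\varphi'_{kx}$ for $k\in K'$, and $\widehat\varphi'_x=0$ unless $x$ is primitive.
\item[(b)] We have $\|\cD\varphi'\|=N^{n/2}\|\cD\varphi'_{\new}\|$.
\item[(c)] For every row $\xi$, $\int_{K'}\psi_{\fN}(\xi k\eta^t)\sigma(k)\varphi'\,dk=c_{\fN}\varphi'_\xi$.
\item[(d)] Let $v<\infty$, with $\psi_v$ made unramified as in \S\ref{newv}. Let $W_v$ be the newvector of $\pi_v$, and $W'_v$ the local component of $\varphi'$. For $\Re s$ large,
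\[
\int_{U_n(F_v)\backslash H(F_v)}W_v(h\iota_v)W'_v(h)|\det h|^{s-\frac12}dh=c_vL(s,\pi_v\times\sigma_v),
\]
where $c_v$ is the factor of $c_{\fN}$ at $v$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first identity follows from $\varphi'_{\xi k}=\sigma(k^{-1})\varphi'_\xi$. Suppose that $x$ is imprimitive at $v$, and let $b=\operatorname{ord}_v\fN$. Then $\widehat\varphi'_x$ is fixed by a conjugate of the group of $k\in H(\mathcal{O}_v)$ with $k\eta^t\equiv\eta^t\bmod\varpi^{b-1}$. Applying the inverse transpose, we get a vector of level $b-1$ in $\widetilde\sigma_v$, which has conductor exponent $b$. So the vector is zero, and (a) follows.

Plancherel's formula gives $\sum_x\|\cD\widehat\varphi'_x\|^2=N^n\sum_\xi\|\cD\varphi'_\xi\|^2$. Each side has $N^n/c_{\fN}$ equal terms and the others vanish, which gives (b). In view of (a), part (c) is Fourier inversion.

For (d), first let $b\geq1$, and let $W'_\xi$, $\widehat W'_x$ be the local versions of $\varphi'_\xi$, $\widehat\varphi'_x$. The vector $W_v$ is fixed by $H(\mathcal{O}_v)$. By (a), the zeta integral of $\pi_v(u(x/\bn_v))W_v$ and $\widehat W'_x$ therefore equals the integral in (d) for primitive $x$, and vanishes otherwise. Moreover $W_v(hu(x/\bn_v))=\psi_v(\eta hx/\bn_v)W_v(h)$, and $\eta h$ is integral whenever $W_v(h)\neq0$. Summing over $x$, we find that the integral in (d) equals
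\[
c_v\int W_v(h)W'_{\eta h}(h)|\det h|^{s-\frac12}dh.
\]
Write $h=\varpi^\mu k$ with $\mu\in\mathbb{Z}^n$. Then $W'_{\eta h}(h)$ is zero unless $\mu_n=0$, in which case it is the value of the newvector of $\sigma_v$ at $\varpi^\mu$. Let $\alpha$, $\alpha'$ list the inverse roots for $\pi_v$, $\sigma_v$. Since $\alpha'$ has at most $n-1$ entries, \eqref{shintani} and Cauchy's identity give
\[
c_v\sum_\mu s_\mu(\alpha)s_\mu(\alpha')q_v^{-(\mu_1+\dots+\mu_n)s}=c_v\prod_{i,j}(1-\alpha_i\alpha'_jq_v^{-s})^{-1}.
\]
For $b=0$ the same formula follows directly from \eqref{shintani}.

The product is $L(s,\pi_v\times\sigma_v)$ if either representation is unramified. In Theorem \ref{C}, each of the two parameters at $\fq$ is the sum of one tamely ramified character and of unramified characters, and the product of the two ramified characters is ramified. So the product is again the $L$-factor, and the conductor exponent of $\pi_{\fq}\times\sigma_{\fq}$ is $(n-1)+n+1=2n$.
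\end{proof}

\subsection{Construction of the Test Function}\label{tf}
Fix a large integer $A$. Fix a compact neighborhood $\Omega_\infty$ of $1$ in $G(F_\infty)$ so small that
\begin{equation}\label{small}
|ey-e|_\infty<\tfrac12,\qquad|y^{-1}e^t-e^t|_\infty<\tfrac12\qquad(y\in\Omega_\infty\Omega_\infty^{-1}).
\end{equation}
A parametrix for a high power of an elliptic operator \cite[\S4]{Art78} gives $f_{1,\infty},f_{2,\infty}\in C_c^A(G(F_\infty))$, supported in $\Omega_\infty$, and $\cD_1,\cD_2$ such that $\varphi=\sum_iR(f_{i,\infty})\cD_i\varphi$ for every smooth $\varphi$. Here $R$ is right convolution. Put
\[
f_{\fM}(k)=V_{\fM}\,\mathbf{1}_{K_0(\fM)}(k)\prod_{v\mid\fM}\overline{\omega}_v(k_{n+1,n+1}),\qquad f_i=f_{i,\infty}\otimes f_{\fM},
\]
where $\omega$ is the central character of $\pi$. Then
\begin{equation}\label{param}
\varphi_\pi=R(f_1)\cD_1\varphi_\pi+R(f_2)\cD_2\varphi_\pi.
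\end{equation}

\section{The Relative Trace Formula}\label{sec3}
Fix a nonzero smooth function $V\geq0$ supported in $[1,2]$. For $X>0$ and a function $\phi$ on $[H]$, put $\phi_X(h)=\phi(h)V(X|\det h|)$. For an automorphic form $\varphi$ on $G$ define
\[
\cP_X(\varphi)=\int_{[H]}\varphi(h\iota)\varphi'_X(h)\,dh.
\]
For $f\in C_c(G(\A))$ we have
\begin{equation}\label{psi}
\cP_X(R(f)\varphi)=\int_{[G]}\varphi(g)\Psi(g)\,dg,\qquad
\Psi(g)=\int_{[H]}\varphi'_X(h)\sum_{\gamma\in G(F)}f(\iota^{-1}h^{-1}\gamma g)\,dh.
\end{equation}
Put $J(f,X)=\int_{[G]}|\Psi|^2$ and $f^*(g)=\overline{f(g^{-1})}$. Unfolding gives
\begin{equation}\label{rtf}
J(f,X)=\int_{[H]}\int_{[H]}\varphi'_X(h_1)\overline{\varphi'_X(h_2)}\sum_{\gamma\in G(F)}(f*f^*)(\iota^{-1}h_1^{-1}\gamma h_2\iota)\,dh_1dh_2.
\end{equation}
All these integrals converge absolutely, because $\varphi'_X$ is rapidly decreasing on $[H]$.

For $\gamma\in G(F)$ write
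\begin{equation}\label{inv}
e\gamma=(c,a),\qquad\gamma^{-1}e^t=\begin{pmatrix}r\\b\end{pmatrix},\qquad\text{so that}\quad cr+ab=1.
\end{equation}
Here $c$ is a row, $r$ is a column, and $a,b\in F$. The quadruple $(c,r,a,b)$ determines the coset $H(F)\gamma$. In analogy with \cite{Yan23c} we decompose
\begin{equation}\label{geo}
J(f,X)=J_{\sm}(f,X)+J_{\du}(f,X)+J_{\Reg}(f,X).
\end{equation}
The first term collects the $\gamma\in P(F)$, the second the $\gamma\notin P(F)$ with $r=0$, and the third all remaining $\gamma$.

\section{The Spectral Side: Unfolding and Bounds}\label{sec4}
Put $w(y)=\min\{y^{\eps},y^2\}$ and $J(X)=J(f_1,X)+J(f_2,X)$. The purpose of this section is the following estimate.

\begin{thm}\label{spec}
Let $\fM$ and $\fN$ be coprime, and put $Y=(M^nN^{n+1})^{1/2}$. There is $X_0\gg1$ such that, with
\[
\mathcal{I}=\int_{X_0}^\infty J(X)^{\frac12}\,w(Y/X)\,\frac{dX}X,
\]
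the left side of \eqref{1.1} is $\lle\mathcal{I}^2$, and the left side of \eqref{1.2} is $\lle\mathcal{I}+1$.
\end{thm}

\subsection{Periods and Central Values}
The next two lemmas also apply in the setting of Theorem \ref{C}. In all our cases $L(s)=L(s,\pi\times\sigma)$ is entire, since no $\pi_j$ is a twist of $\widetilde\sigma$ by a power of $|\cdot|$.

\begin{lemma}\label{unfold}
There is an entire function $G_0$, independent of $\pi$, with $|G_0(0)|\asymp1$ and uniformly rapidly decreasing in vertical strips, such that
\[
\cP_X(\varphi_\pi)=\frac1{2\pi i}\int_{(2)}L(1/2+s)G_0(s)X^s\,ds.
\]
Moreover, $\cP_X(\varphi_\pi)=0$ for $X<X_0$, where $X_0\gg1$.
\end{lemma}
\begin{proof}
Expand $\varphi_\pi$ in a Fourier series along $U$. The constant term at $h\iota$ is right $K'$-invariant in $h$, so it contributes nothing by Lemma \ref{test}(c) with $\xi=0$. The other frequencies form the $H(F)$-orbit of $\eta$. Unfolding this orbit, and then the Whittaker expansion of $\varphi'$, gives
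\[
\cP_X(\varphi_\pi)=\int_{U_n(\A)\backslash H(\A)}W_{\varphi_\pi}(h\iota)W_{\varphi'}(h)V(X|\det h|)\,dh.
\]
This does not require $\pi$ to be cuspidal. The first step converges absolutely since $\varphi'_X$ is rapidly decreasing. For the second, uniform moderate growth makes the $\eta$-th Fourier coefficient of $\varphi_\pi$ decay rapidly in $\eta h$, while $W_{\varphi'}$ decays rapidly in the simple roots of $H$ and $|\det h|$ is confined by $V$.

Now apply Mellin inversion to $V$ and use Lemma \ref{test}(d). We obtain the formula with
\[
G_0(s)=cD_0^sZ_\infty(1/2+s)\int_0^\infty V(y)y^{-s}\frac{dy}y,\qquad|c|\asymp D_0\asymp1.
\]
This is the Mellin transform of a smooth function supported in a fixed compact subset of $(0,\infty)$, which gives the last claim.
\end{proof}

\begin{lemma}\label{afe}
With $Y_\pi=C(\pi\times\sigma)^{1/2}$ we have
\[
L(1/2,\pi\times\sigma)\ll\int_{X_0}^\infty|\cP_X(\varphi_\pi)|\,w(Y_\pi/X)\,\frac{dX}X.
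\]
\end{lemma}
\begin{proof}
For a holomorphic function $g$ write $\bar g(s)=\overline{g(\bar s)}$. We may replace $Y_\pi^2$ by the conductor in the functional equation. The latter reads
\[
L(1/2-s)=\epsilon\,Y_\pi^{2s}\gamma(s)\bar L(1/2+s),\qquad\gamma(s)=\frac{\bar L_\infty(1/2+s)}{L_\infty(1/2-s)},\qquad|\epsilon|=1.
\]
Let $p(s)=\prod_j(1-s/s_j)$, where $s_j$ runs with multiplicity over the $O(1)$ poles of $\bar L_\infty(1/2+s)$ with $\Re s_j\geq\eps/2$. Then $p\gamma$ is holomorphic and uniformly of polynomial growth on $\eps\leq\Re s\leq2$. A contour shift gives
\begin{align*}
|G_0(0)|^2L(1/2)={}&\frac1{2\pi i}\int_{(2)}L(1/2+s)G_0(s)\cdot\frac{\bar G_0(-s)p(-s)}s\,Y_\pi^s\,ds\\
&+\frac{\epsilon}{2\pi i}\int_{(2)}\bar L(1/2+s)\bar G_0(s)\cdot\frac{G_0(-s)p(s)\gamma(s)}s\,Y_\pi^s\,ds.
\end{align*}
Insert $L(1/2+s)G_0(s)=\int\cP_X(\varphi_\pi)X^{-s}dX/X$ and its conjugate. Each remaining integral over $s$ may be taken on $\Re s=\eps$ or on $\Re s=2$, so it is $\ll w(Y_\pi/X)$.
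\end{proof}

\subsection{Proof of Theorem \ref{spec}}\label{bessel}
Let $f=f_i$. The function $\Psi$ in \eqref{psi} is supported on $|\det g|\asymp1/X$. Its average against $\omega$ over the central subgroup $\mathbb{R}_{>0}$ therefore has norm $\ll J(f,X)^{1/2}$ on $\mathbb{R}_{>0}\backslash[G]$. For cuspidal $\pi$ we have $\|\cD_i\varphi_\pi\|\lle1$ by \eqref{norm}, \S\ref{conv} and Lemma \ref{kir}. So \eqref{param} and Bessel's inequality give
\[
\sum_{\pi\in\mathcal{A}_0(\fM,\omega)}|\cP_X(\varphi_\pi)|^2\lle J(X).
\]
Since $Y_\pi\ll Y$, the first claim follows from Lemma \ref{afe} and Minkowski's inequality.

Now let $\pi=\pi_1\boxplus\dots\boxplus\pi_r$ with $r\geq2$, where $\pi_j$ has rank $n_j$. Put $\pi_\lambda=\boxplus_j\pi_j|\cdot|^{\lambda_j}$, with $\lambda$ in a unit cube $\mathcal{B}$ centered at $0$ in the space $\{\lambda\in(i\mathbb{R})^r:\sum n_j\lambda_j=0\}$. All $\pi_\lambda$ have the same conductor and central character. Let
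\[
\Delta(\lambda)=\prod(\lambda_j-\lambda_k-t_{jk}),
\]
the product being over the pairs $j<k$ with $\pi_j|\cdot|^{t_{jk}}\simeq\pi_k$ for some $t_{jk}\in i\mathbb{R}$. Note that $t_{jk}\ll1$. By \eqref{norm} and \S\ref{conv}, we have $\|\cD_i\varphi_{\pi_\lambda}\|\lle|\Delta(\lambda)|^{-1}$ when $\Delta(\lambda)\neq0$.

Bessel's inequality holds for the continuous spectrum by Langlands' decomposition \cite{Art79}, and it extends from $K$-finite to smooth vectors by \cite{Lap08}. It gives $\int_{\mathcal{B}}|\Delta(\lambda)\cP_X(\varphi_{\pi_\lambda})|^2|d\lambda|\lle J(X)$. As before, we deduce
\begin{equation}\label{eis}
\int_{\mathcal{B}}|\Delta(\lambda)L(1/2,\pi_\lambda\times\sigma)|^2\,|d\lambda|\lle\mathcal{I}^2.
\end{equation}

The function $L(1/2,\pi_\lambda\times\sigma)$ is entire in $\lambda$ and is $(MN)^{O(1)}$ on bounded sets. So it differs by at most $1$ on $\mathcal{B}$ from a Taylor polynomial $p$ of degree $d\ll\log MN$. By Markov's inequality, $|p|\geq\frac12\sup_{\mathcal{B}}|p|$ on a subcube of side $\gg d^{-2}$. On that subcube $\int|\Delta|^2\gg d^{-O(1)}$, because $\Delta$ is a product of $O(1)$ affine forms with fixed nonzero linear parts. Hence \eqref{eis} gives $\sup_{\mathcal{B}}|p|\lle\mathcal{I}+1$. Taking $\lambda=0$ completes the proof. \qed

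\section{The Geometric Side: Weighted Lattice Point Counts}\label{sec5}
In this section $\phi\in\sigma$ is a smooth pure tensor fixed by $K'(\fN)$. Put
\[
\cS(\phi)^2=\Big(\Res_{s=1}L^S(s,\sigma\times\widetilde\sigma)\Big)^{-1}\sum_{\cD}\|\cD\phi\|^2,
\]
where $\cD$ runs over a basis of the operators of order at most $A$. By \eqref{norm} and Lemmas \ref{kir} and \ref{test}(b),
\begin{equation}\label{sob}
\cS(\varphi'_\xi)^2\lle1,\qquad\cS(\varphi')^2\lle N^n.
\end{equation}

Call an $\Oh$-lattice in $\A_{\fin}^n$ \emph{admissible} if it is the product of a finite idele and a lattice between $\fN\Oh^n$ and $\Oh^n$. For admissible lattices $\cL$ of rows and $\cL'$ of columns, define
\begin{align*}
\nu(h)&=\#\{0\neq c\in F^n:\ |ch_\infty|_\infty\leq1,\ ch_{\fin}\in\cL\},&m&=X\Vol(\cL),\\
\nu'(h)&=\#\{0\neq r\in F^n:\ |h_\infty^{-1}r|_\infty\leq1,\ h_{\fin}^{-1}r\in\cL'\},&m'&=X^{-1}\Vol(\cL').
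\end{align*}
Thus $m$ and $m'$ are the expected sizes of $\nu$ and $\nu'$ when $|\det h|\asymp1/X$.

\begin{prop}\label{count}
The integrals of $1$, $\nu$, $\nu'$ and $\nu\nu'$ against $|\phi_X|^2dh$ on $[H]$ are $\lle\cS(\phi)^2$ times
\[
1,\qquad m,\qquad m',\qquad mm'+\sqrt{mm'},
\]
respectively.
\end{prop}

\subsection{A Mean Value Estimate}
\begin{lemma}\label{mean}
Let $E=\prod_vE_v\subseteq\Oh^n$ be a union of cosets of $\fN\Oh^n$, and put $\Phi(y)=(1+|y_\infty|_\infty)^{-A}\mathbf{1}_E(y_{\fin})$. Then
\[
\int_{[H]}|\phi(h)|^2\sum_{0\neq c\in F^n}\Phi(ch)\,|\det h|^{1+\eps}dh\lle\Vol(E)\,\cS(\phi)^2.
\]
\end{lemma}
\begin{proof}
Let $\otimes W_v$ be the Whittaker function of $\phi$. The integral unfolds to a constant times $L^S(1+\eps,\sigma\times\widetilde\sigma)\prod_{v\in S}I_v(1+\eps)$, where
\[
I_v(s)=\int_{U_n(F_v)\backslash H(F_v)}|W_v(h)|^2\Phi_v(\eta h)|\det h|^sdh,
\]
and the archimedean places are taken together. Integrating first over the mirabolic subgroup and using the invariance of the norm, we get $I_v(1)\asymp\|W_v\|^2\int\Phi_v$. It remains to remove the factor $|\det h|^\eps$.

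Write $h=\diag(a_1,\dots,a_n)k$. At a finite place the integrand vanishes unless $|a_n|_v\leq1$ and $|a_i/a_{i+1}|_v\leq|\bd\bn|_v^{-1}$. Hence $|\det h_{\fin}|\ll N^{n^2}$ on the support. At infinity, the root vectors show that $|a_i/a_{i+1}|\,|W_\infty(h)|$ is bounded by the first derivatives of $W_\infty$ at $h$. Iterating this gives
\[
|\det h|^\eps|W_\infty(h)|^2\ll(1+|\eta h|_\infty)^{O(1)}\sum_{\cD}|\cD W_\infty(h)|^2.
\]
The lemma now follows from the formula for $I_v(1)$, from \eqref{norm} and from \S\ref{conv}.
\end{proof}

\subsection{Geometry of Numbers}
For a lattice $\Lambda\subset\mathbb{R}^D$ with successive minima $\lambda_1\leq\dots\leq\lambda_D$, put
\[
\Theta(\Lambda)=\frac{\covol\Lambda}{\lambda_1^D}+\frac{\lambda_D^D}{\covol\Lambda}.
\]
We use Minkowski's theorem $\prod\lambda_i\asymp\covol\Lambda$ and Mahler's relation $\lambda_D(\Lambda)\lambda_1(\Lambda^*)\asymp1$ for the dual lattice \cite[Ch.~VIII]{Cas59}. In particular, both terms of $\Theta$ are $\gg1$.

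\begin{lemma}\label{geonum}
Let $\nu$ be the number of nonzero points of $\Lambda$ in the unit ball, and let $m=1/\covol\Lambda$. Then $\nu\ll m+\sqrt{m\Theta}$ and $\nu\ll m\Theta$.
\end{lemma}
\begin{proof}
Let $j$ be the number of $\lambda_i\leq1$. We may assume $j\geq1$. Then $\nu\ll(\lambda_1\cdots\lambda_j)^{-1}$. If $j\leq D/2$, this is at most $\lambda_1^{-D/2}\leq\sqrt{m\Theta}$. If $j>D/2$, it is
\[
\asymp m\lambda_{j+1}\cdots\lambda_D\leq m\max\{1,\lambda_D^{D/2}\}\leq m+\sqrt{m\Theta}.
\]
The second bound follows from the first, since $\Theta\gg1$ and $m\Theta\geq\lambda_1^{-D}\geq1$.
\end{proof}

\subsection{Proof of Proposition \ref{count}}
Let $D=n[F:\mathbb{Q}]$ and $\Lambda(h)=\{ch_\infty:c\in F^n,\ ch_{\fin}\in\cL\}$. This lattice has covolume $\asymp|\det h|/\Vol(\cL)$. Define $\Lambda'(h)$ similarly from $\cL'$, and put $\Theta=\Theta(\Lambda(h))$, $\Theta'=\Theta(\Lambda'(h))$. We claim that
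\begin{equation}\label{theta}
\int_{[H]}|\phi_X|^2(\Theta+\Theta')\,dh\lle\cS(\phi)^2.
\end{equation}
The functions $|\phi|$, $\Theta$ and $\Theta'$ are invariant under the central subgroup $\mathbb{R}_{>0}$, so we may integrate over $\mathbb{R}_{>0}\backslash[H]$ instead. To bound the integral of $\Theta$ we may assume, after a central translation, that $\fN\Oh^n\subseteq\cL\subseteq\Oh^n$. Take $E=\cL$ in Lemma \ref{mean}, and keep only a shortest vector of $\Lambda(h)$. With $s=1+\eps$ we get
\[
\int_0^\infty\sum_{c\neq0}\Phi(cth)|\det th|^s\frac{dt}t\gg\Big(\frac{|\det h|}{\lambda_1^D}\Big)^s\gg\Vol(\cL)^s\,\frac{\covol\Lambda(h)}{\lambda_1^D}.
\]
Since $\Vol(\cL)\geq N^{-n}$, the lemma bounds the contribution of the first term of $\Theta$.

Under the trace pairing, the dual of a lattice of type $\Lambda(h)$ is of type $\Lambda'(h)$, and conversely. Also, the transpose of a lattice of type $\Lambda'(h)$ is of type $\Lambda({}^th^{-1})$. So the other three terms are covered by Mahler's relation and the same argument, applied to $\phi$ or to the form $\phi({}^th^{-1})$ in $\widetilde\sigma$. These two forms have comparable $\cS$. This proves \eqref{theta}.

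The first three bounds follow from \eqref{theta} and Lemma \ref{geonum}. For the last one, assume by symmetry that $m\leq m'$. Then $m\sqrt{m'}\leq mm'+\sqrt{mm'}$, and Lemma \ref{geonum} gives
\[
\nu\nu'\ll\nu m'+\nu\sqrt{m'\Theta'}\ll mm'\Theta+(m+\sqrt{m\Theta})\sqrt{m'\Theta'}\ll(mm'+\sqrt{mm'})(\Theta+\Theta').
\]
We conclude by \eqref{theta}. \qed

\section{The Geometric Side: the Orbital Integral $J_{\sm}$}\label{sec6}
\begin{prop}\label{propsmall}
For $f\in\{f_1,f_2\}$ we have $J_{\sm}(f,X)\lle X^\eps M^n$.
\end{prop}
\begin{proof}
Let $\Psi_P$ be defined like $\Psi$, with $\gamma$ restricted to $P(F)$. By unfolding and Parseval's identity,
\[
J_{\sm}(f,X)=\int_{P(F)\backslash G(\A)}|\Psi_P|^2\asymp\int_{H(F)U(\A)\backslash G(\A)}\sum_{\zeta\in F^n}|\Psi_\zeta(g)|^2dg,
\]
where
\[
\Psi_\zeta(g)=\int_{H(\A)}\varphi'_X(h)\int_{\A^n}f(\iota^{-1}h^{-1}u(y)g)\psi(\zeta y)\,dy\,dh.
\]
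Put $\widehat f(\xi,g)=\int_{\A^n}f(u(y)g)\psi(\xi y)dy$. Replacing $y$ by $h(y+\eta^t/\bn)$ gives
\[
\Psi_\zeta(g)=\int_{H(\A)}\varphi'_X(h)\,\psi(\zeta h\eta^t/\bn)\,\widehat f(\zeta h,h^{-1}g)\,|\det h|\,dh.
\]
The function $f$ is left invariant under $P(\Oh)$. Therefore $\widehat f(\xi,g)=0$ unless $\bd\xi_{\fin}\in\Oh^n$, and $\widehat f(\xi k,k^{-1}g)=\widehat f(\xi,g)$ for $k\in K'$. Replace $h$ by $hk$ and average over $K'$. By Lemma \ref{test}(c), this replaces $\varphi'(h)\psi(\zeta h\eta^t/\bn)$ by $c_{\fN}\varphi'_{\bd\zeta h_{\fin}}(h)$.

Let $\Omega=\Omega_\infty K_0(\fM)$. Integration by parts gives
\[
\widehat f(\xi,g)\ll V_{\fM}(1+|\xi_\infty|_\infty)^{-A}\,\mathbf{1}_{U(\A)\Omega}(g).
\]
For given $g$, the set of $h$ with $h^{-1}g\in U(\A)\Omega$ has volume $O(1)$. So the Cauchy--Schwarz inequality gives
\[
\sum_\zeta|\Psi_\zeta(g)|^2\ll\frac{V_{\fM}^2}{X^2}\int_{H(\A)}\mathcal{Q}(h)\,\mathbf{1}_{U(\A)\Omega}(h^{-1}g)\,dh,
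\]
where
\[
\mathcal{Q}(h)=\sum_{\xi\bmod\fN}|(\varphi'_\xi)_X(h)|^2\sum_{\substack{\zeta\in F^n\\ \bd\zeta h_{\fin}\in\xi+\fN\Oh^n}}(1+|\zeta h_\infty|_\infty)^{-A}.
\]
Only primitive $\xi$ occur, so $\zeta\neq0$. We have $V(X|\det h|)^2\ll(X|\det h|)^{1+\eps}$. After a central translation by $\bd$, Lemma \ref{mean} and \eqref{sob} show that each $\xi$ contributes $\lle X^{1+\eps}N^{-n}$ to $\int_{[H]}\mathcal{Q}$. Finally, $U(\A)\backslash hU(\A)\Omega$ has volume $\ll|\det h|^{-1}V_{\fM}^{-1}\asymp X/V_{\fM}$. Hence
\[
J_{\sm}(f,X)\ll\frac{V_{\fM}}X\int_{[H]}\mathcal{Q}(h)\,dh\lle X^\eps M^n.\qedhere
\]
\end{proof}

\section{The Geometric Side: Dual and Regular Orbital Integrals}\label{sec7}
\begin{thm}\label{thmreg}
Let $\fM$ and $\fN$ be coprime, and let $f\in\{f_1,f_2\}$. Then
\[
J_{\du}(f,X)\lle X/N,\qquad J_{\Reg}(f,X)\lle N^n+M^{\frac n2}N^{\frac{n-1}2}.
\]
\end{thm}

\subsection{The Support Conditions}
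The function $f*f^*$ is $O(V_{\fM})$ and is supported in the symmetric set $\Omega'=\Omega_\infty\Omega_\infty^{-1}K_0(\fM)$. Suppose that $y=\iota^{-1}h_1^{-1}\gamma h\iota\in\Omega'$. In the notation \eqref{inv},
\[
ey=(ch,\ a+ch\eta^t/\bn),\qquad y^{-1}\iota^{-1}e^t=\begin{pmatrix}h^{-1}r-b\eta^t/\bn\\b\end{pmatrix}.
\]
At infinity, \eqref{small} gives
\begin{equation}\label{arch}
|ch_\infty|_\infty\leq1,\qquad|h_\infty^{-1}r|_\infty\leq1,\qquad|a-1|_\infty<\tfrac12,\qquad|b-1|_\infty<\tfrac12.
\end{equation}
At the finite places the vector $\bn\iota^{-1}e^t$ is integral. We obtain $a,b\in\fN^{-1}$ and
\begin{equation}\label{cong}
ch_{\fin}\in\fM\Oh^n,\qquad ch_{\fin}\eta^t\equiv-\bn a,\qquad\bn^2h_{\fin}^{-1}r\equiv\bn b\,\eta^t\pmod{\fN}.
\end{equation}
If $c=0$, then $a-1$ is an algebraic integer all of whose conjugates are smaller than $1$ in absolute value. So $a=1$ and $\gamma\in P(F)$. Thus $c\neq0$ in $J_{\du}$ and $J_{\Reg}$.

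Let $\mathcal{R}_{\du}(h)$ and $\mathcal{R}_{\Reg}(h)$ count the quadruples with $c\neq0$, $a,b\in\fN^{-1}$ and $cr+ab=1$ that satisfy \eqref{arch} and \eqref{cong}, with $r=0$ and $r\neq0$ respectively.

\begin{lemma}\label{schur}
For $*\in\{\du,\Reg\}$ we have
\[
J_*(f,X)\lle\frac{M^n}{N^n}\int_{[H]}|\varphi'_X(h)|^2\,\mathcal{R}_*(h)\,dh.
\]
\end{lemma}
\begin{proof}
Each of the two sets of $\gamma$ is stable under inversion. So, after bounding $f*f^*$ by $O(V_{\fM})\mathbf{1}_{\Omega'}$, the kernel in \eqref{rtf} is symmetric in $h_1$ and $h_2$. We may then replace $|\varphi'_X(h_1)\varphi'_X(h_2)|$ by $|\varphi'_X(h_2)|^2$. Unfold $h_1$ to $H(\A)$, so that $\gamma$ runs over $H(F)\backslash G(F)$. For given $\gamma$ and $h_2$, the relevant $h_1$ lie in a translate of $H(\A)\cap\iota\Omega'\Omega'\iota^{-1}$. This set is bounded at infinity. Its finite part is $\{k\in K':k\eta^t\equiv\eta^t\bmod\fN\}$, which has volume $c_{\fN}N^{-n}$.
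\end{proof}

\subsection{Averaging over the Center}
For $\fb\mid\fN$, let $\nu_{\fb}$ and $\nu'_{\fb}$ be the counting functions of \S\ref{sec5} for the admissible lattices
\[
\cL_{\fb}=\{y\in\fM\Oh^n:\ y\eta^t\in\fb\Oh\},\qquad\cL'_{\fb}=\bn^{-2}(\fb\Oh\eta^t+\fN\Oh^n).
\]
Since $\fM$ and $\fN$ are coprime, their expected sizes are
\begin{equation}\label{means}
m_{\fb}=\frac X{M^nN_F(\fb)},\qquad m'_{\fb}=\frac{N^{n+1}}{XN_F(\fb)}.
\end{equation}

\begin{lemma}\label{center}
Give $\Oh^\times$ volume $1$. For every $h\in H(\A)$,
\begin{align*}
\int_{\Oh^\times}\mathcal{R}_{\du}(hz)\,dz&\lle\frac1N\sum_{\fb\mid\fN}N_F(\fb)\,\nu_{\fb}(h),\\
\int_{\Oh^\times}\mathcal{R}_{\Reg}(hz)\,dz&\lle\frac1N\sum_{\fb\mid\fN}N_F(\fb)\,\nu_{\fb}(h)\nu'_{\fb}(h).
\end{align*}
\end{lemma}
\begin{proof}
Replacing $h$ by $hz$ only affects the two congruences in \eqref{cong}. They become
\[
z\,ch_{\fin}\eta^t\equiv-\bn a,\qquad\bn^2h_{\fin}^{-1}r\equiv z\,\bn b\,\eta^t\pmod{\fN}.
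\]
Fix a quadruple for which they have a solution $z$, and put $\fb=a\fN+b\fN+\fN$. Then $ch_{\fin}\in\cL_{\fb}$ and $h_{\fin}^{-1}r\in\cL'_{\fb}$. If $z'$ is another solution, then $z-z'$ annihilates both $\bn a$ and $\bn b$ modulo $\fN$. Hence $z\equiv z'\bmod\fN\fb^{-1}$, and the solutions have measure $\lle N_F(\fb)/N$.

Now fix $c$ and $r$. This fixes $ab=1-cr$, which is nonzero and bounded at infinity by \eqref{arch}. The ideal $a\fN$ divides the integral ideal $ab\fN^2$, of norm $O(N^2)$, so it has $O(N^\eps)$ possible values. Each value comes from $O(1)$ elements $a$ satisfying \eqref{arch}, since the ratio of two of them is a unit with bounded conjugates. So there are $O(N^\eps)$ pairs $(a,b)$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thmreg}}
We have $|\varphi'_X(hz)|=|\varphi'_X(h)|$ for $z\in\Oh^\times$. We may therefore replace $\mathcal{R}_*$ in Lemma \ref{schur} by its average over $z$. Lemma \ref{center}, Proposition \ref{count} and \eqref{sob} now give
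\[
J_{\du}\lle\frac{M^n}N\sum_{\fb\mid\fN}N_F(\fb)m_{\fb},\qquad
J_{\Reg}\lle\frac{M^n}N\sum_{\fb\mid\fN}N_F(\fb)\Big(m_{\fb}m'_{\fb}+\sqrt{m_{\fb}m'_{\fb}}\Big).
\]
Inserting \eqref{means} gives the theorem. \qed

\begin{remark}
By \eqref{arch} and \eqref{cong}, the number $cr$ lies in $\fM\fN^{-2}$ and is bounded at infinity. So only terms with $cr=0$ survive once $M/N^2$ is large. This is the stability of \cite{MR12,FW09,Yan23c}.
\end{remark}

\section{The Geometric Side: Joint Ramification}\label{sec8}
We now take $\fM=\fN=\fq$ as in Theorem \ref{C}, with $q$ large. Fix $1\leq j\leq n+1$. For a prime $\fl\neq\fq$, let $T_{\fl}$ be $N_F(\fl)^{-jn/2}$ times the characteristic function of the integral matrices in $G(F_{\fl})$ whose determinant has valuation $j$. For $L\geq2$, coefficients $|x_{\fl}|\leq1$ and $f\in\{f_1,f_2\}$, put
\[
f^\sharp=f*\sum_{L\leq N_F(\fl)\leq2L}x_{\fl}T_{\fl}.
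\]

\begin{thm}\label{joint}
There is $B=B(n)\geq2n+3$ such that, for $L^B\leq q$,
\[
J(f^\sharp,X)\lle q^n\Big(L^{1+2\theta_n}+L^Bq^{-\frac14}\Big(\frac X{q^n}+\frac{q^n}X\Big)\Big).
\]
\end{thm}

We expand $f^\sharp*f^{\sharp*}$ and treat each pair $(\fl_1,\fl_2)$ separately. Put $\fa=(\fl_1\fl_2)^j$. On the support of $T_{\fl_1}*T_{\fl_2}^*$, both $g$ and $g^{-1}$ have entries in $\fa^{-1}\Oh$.

For $\mu\in\mathbb{Z}^m$ write $\rho(\mu)=\frac12\sum_{i<k}|\mu_i-\mu_k|$. Let $\fl\mid\fa$ and $\ell=N_F(\fl)$. The double coset of $\varpi^\mu$ has volume $\asymp\ell^{2\rho(\mu)}$. The component $T$ of $T_{\fl_1}*T^*_{\fl_2}$ at $\fl$ has Satake transform $O(1)$ on the tempered spectrum. So $\|T\|_2\ll1$ by Plancherel's formula, and
\begin{equation}\label{hecke}
T(\varpi^\mu)\ll\ell^{-\rho(\mu)}.
\end{equation}

\subsection{The Diagonal Terms}\label{diag}
Suppose that $c=0$ and $r=0$, so that $\gamma\in aH(F)$ with $a$ central. Then $a$ is near $1$ at infinity, is a unit outside $\fa$, and has bounded valuation at $\fl_1$ and $\fl_2$. There are $O(1)$ such $a$. Each contributes
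\[
\ll\int_{H(\A)}|(f*f^**T_{\fl_1}*T_{\fl_2}^*)(a\iota^{-1}h\iota)|\,|\langle\sigma(h)\varphi',\varphi'\rangle|\,dh.
\]
Bound the matrix coefficient by $\|\varphi'\|^2\lle q^n$ times the absolute values of the spherical functions of $\sigma$ at the primes dividing $\fa$. The integral at $\fq$ is $\ll V_{\fq}q^{-n}\ll1$, and the places not dividing $\fa\fq$ give $O(1)$.

At $\fl\mid\fa$ only $O(1)$ double cosets of elements $\varpi^\mu\in H(F_{\fl})$ occur. Put $|\mu|=\sum|\mu_i|$. By Macdonald's formula and \S\ref{ram}, the spherical function integrates to $O(\ell^{\rho(\mu)+\theta_n|\mu|})$ over such a coset. Since $\rho((\mu,0))=\rho(\mu)+|\mu|/2$, the coset contributes $\ll\ell^{(\theta_n-1/2)|\mu|}$ by \eqref{hecke}. If $\fl_1\neq\fl_2$, the coset $\mu=0$ contributes at most $\sup|T_{\fl}|\leq\ell^{-1}$.

The places dividing $\fa$ therefore give $O(1)$ if $\fl_1=\fl_2$, and $O(L^{2\theta_n-1})$ otherwise. Summed over all pairs, the diagonal terms are $\lle q^nL^{1+2\theta_n}$.

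\subsection{A Bilinear Form over the Residue Field}
Let $\mathbb{F}=\mathcal{O}_F/\fq$, and let $\chi$ be a nontrivial character of $\mathbb{F}^\times$, extended by zero. For functions $u_1,u_2$ on columns $x\in\mathbb{F}^n$, put $\mathbf{u}_i(x,z)=u_i(x)\chi(z)$. For $g\in G(\mathbb{F})$ put
\[
\mathbf{B}(g)=\frac1{q-1}\sum_{y\in\mathbb{F}^{n+1}}\mathbf{u}_1(gy)\overline{\mathbf{u}_2(y)}.
\]
Norms are taken with counting measure, and $\widehat u(\xi)=q^{-n/2}\sum_x\psi_{\fq}(\xi x)u(x)$.

\begin{lemma}\label{weil}
Attach $(c,r,a,b)$ to $g$ as in \eqref{inv}, and suppose that $ab\neq0$. Then
\[
\mathbf{B}(g)\ll\|u_1\|\Big(q^{-\frac12}\|u_2\|+\min\big\{\|u_2\mathbf{1}_{cx=0}\|,\ \|\widehat u_2\mathbf{1}_{\xi r=0}\|\big\}\Big).
\]
\end{lemma}
\begin{proof}
The Fourier transform on $\mathbb{F}^{n+1}$ replaces $u_i$, $\chi$, $g$ by $\widehat u_i$, $\overline\chi$, ${}^tg^{-1}$, and exchanges $(c,a)$ with $(r^t,b)$. So it suffices to prove the bound with the first entry of the minimum. The part of $u_2$ on $cx=0$ is handled by the Cauchy--Schwarz inequality. Assume from now on that $u_2$ vanishes there.

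If $r=0$, then $g(x,z)=(g'x,cx+az)$ with $g'$ invertible. Since $\sum_z\chi(cx+az)\overline\chi(z)=-\chi(a)$ for $cx\neq0$, we get $\mathbf{B}(g)\ll q^{-1}\|u_1\|\|u_2\|$.

If $r\neq0$, write $y=y_0+s\,g^{-1}e^t+t\,e^t$, with $y_0$ in a fixed complement of the plane spanned by the last two vectors. The argument of $u_1$ depends bijectively on $(y_0,t)$, and that of $u_2$ on $(y_0,s)$. It is therefore enough to show that, for each relevant $y_0$, the matrix
\[
\chi(egy_0+s+at)\,\overline\chi(ey_0+bs+t)\qquad(s,t\in\mathbb{F})
\]
has operator norm $O(\sqrt q)$.

Suppose that $ab\neq1$. Translating $s$ and $t$ removes $y_0$. The row $s=0$ and the column $t=0$ have norm at most $\sqrt q$. The remaining entries depend only on $s/t$, and the eigenvalues of that block are $\sum_{z}\chi(z+a)\overline\chi(bz+1)\chi'(z)$, where $\chi'$ runs over the multiplicative characters. The points $0$, $-a$, $-1/b$ are distinct, so Weil's bound \cite{Wei48} gives $O(\sqrt q)$.

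Suppose that $ab=1$. Put $z_1=egy_0$ and $z_2=a\,ey_0$. If $y=(x,z)$, then $cx=egy-a\,ey=z_1-z_2$. So we may assume that $z_1\neq z_2$. The entries depend only on $s+at$. The singular values are $|\sum_z\chi(z+z_1)\overline\chi(z+z_2)\psi'(z)|$, where $\psi'$ runs over the additive characters, and Weil's bound applies again.
\end{proof}

\subsection{Proof of Theorem \ref{joint}}
By \S\ref{diag}, it remains to bound the contribution $J'$ of the $\gamma$ with $(c,r)\neq(0,0)$, for one pair $(\fl_1,\fl_2)$. In \eqref{rtf}, replace $h_i$ by $h_ik_i$ and average over $k_1,k_2\in H(\mathcal{O}_{\fq})$.

At the place $\fq$, put $d=\diag(\varpi I_n,1)$ with $\varpi=\bn_{\fq}$, and $g=dh_1^{-1}\gamma h_2d^{-1}$. Conjugation by $d$ takes $\iota$ to $u(\eta^t)$, and takes $K_0(\fq)$ to the stabilizer in $G(\mathcal{O}_{\fq})$ of the line $\mathbb{F}e^t$. Write $x_i=k_i\eta^t$. The test function at $\fq$ therefore vanishes unless $g\in G(\mathcal{O}_{\fq})$ and $g(x_2,1)\equiv\lambda(x_1,1)$ for some $\lambda\in\mathbb{F}^\times$. In that case it equals $V_{\fq}\overline\omega_{\fq}(\lambda)$.

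Put $u_i(x)=(\widehat\varphi'_x)_X(h_i)$, so that $u_i(\lambda x)=\omega_{\sigma,\fq}(\lambda)u_i(x)$. Let $\chi$ be the restriction of $\overline{\omega_{\fq}\omega_{\sigma,\fq}}$ to $\mathbb{F}^\times$, which is nontrivial by hypothesis. Then $\mathbf{u}_1(\lambda x_1,\lambda)=\overline\omega_{\fq}(\lambda)u_1(x_1)$. Hence the average over $k_1,k_2$ of the two cusp forms times the test function at $\fq$ is
\[
V_{\fq}(q^n-1)^{-2}\,\mathbf{B}(g)\ll q^{-n}|\mathbf{B}(g)|.
\]

The other components of the test function are $O(1)$. They confine $h_1^{-1}\gamma h_2$ to the symmetric set
\[
\Omega''=\Omega_\infty\Omega_\infty^{-1}\times d^{-1}G(\mathcal{O}_{\fq})d\times\prod_{v\neq\fq}\{y:\ y,y^{-1}\text{ have entries in }\fa^{-1}\mathcal{O}_v\}.
\]
Write $h=h_2$. Then \eqref{arch} holds, and
\begin{equation}\label{lat}
ch_{\fin}\in\fq\fa^{-1}\Oh^n,\qquad h_{\fin}^{-1}r\in\fq^{-1}\fa^{-1}\Oh^n,\qquad a,b\in\fa^{-1}.
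\end{equation}
There are $L^{O(1)}$ pairs $(a,b)$; here and below the exponents depend only on $n$. The nonzero ideals $a\fa$ and $b\fa$ have norm $O(L^{2n+2})$, which is less than $q$. So $a$ and $b$ are units at $\fq$.

The quadruple attached to $g$ is $(ch/\varpi,\varpi h^{-1}r,a,b)$, and Lemma \ref{weil} applies. Let $\|u_2\|_\gamma$ be the first entry of the minimum if $c\neq0$, and the second if $c=0$. Then
\[
\mathbf{B}(g)\ll q^{-\frac14}(\|u_1\|^2+\|u_2\|^2)+q^{\frac14}\|u_2\|_\gamma^2.
\]
As in Lemma \ref{schur}, use symmetry to replace $\|u_1\|$ by $\|u_2\|$, and unfold $h_1$. It runs over a set of volume $L^{O(1)}$. Thus
\[
J'\ll L^{O(1)}q^{-n}\int_{[H]}\sum_{(c,r)\neq(0,0)}\Big(q^{-\frac14}\|u_2\|^2+q^{\frac14}\|u_2\|^2_\gamma\Big)dh,
\]
where $c$ and $r$ satisfy \eqref{arch} and \eqref{lat}.

Let $\nu,\nu'$ be the counting functions for the two lattices in \eqref{lat}. They are right $K'$-invariant, and $m\ll L^{O(1)}X/q^n$, $m'\ll L^{O(1)}q^n/X$. Let $\nu_0,\nu'_0$ belong to the sublattices of index $q$ on which the last coordinate is divisible by one more factor $\fq$.

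We have $\widehat u_2(\xi)=q^{n/2}(\varphi'_\xi)_X(h)$. Open the sums over $x$ and $\xi$ in the norms. In each term, translate $h$ by an element of $K'$ so that $x=\eta^t$ or $\xi=\eta$. This gives
\[
J'\ll L^{O(1)}\int_{[H]}\Big(|\varphi'_X|^2\big(q^{-\frac14}(1+\nu)+q^{\frac14}\nu_0\big)(1+\nu')+q^{n+\frac14}|(\varphi'_\eta)_X|^2\nu'_0\Big)dh.
\]
The expected sizes of $\nu_0$ and $\nu'_0$ are $m/q$ and $m'/q$, and $mm'\ll L^{O(1)}$. Proposition \ref{count} and \eqref{sob} now give
\[
J'\lle L^{O(1)}q^{n-\frac14}(1+m+m').
\]
Summing over $(\fl_1,\fl_2)$ completes the proof. \qed

\section{Proof of the Main Results}\label{sec9}
\subsection{Proof of Theorems \ref{A} and \ref{B}}
Note that $M^{n/2}N^{(n-1)/2}\leq M^n+N^n$. By \eqref{geo}, Proposition \ref{propsmall} and Theorem \ref{thmreg},
\[
J(X)\lle X^\eps(M^n+N^n+X/N)\qquad(X\geq X_0).
\]
Hence $\mathcal{I}^2\lle M^n+N^n+Y/N$. Since $Y/N=M^{n/2}N^{(n-1)/2}$, we get $\mathcal{I}^2\lle M^n+N^n$. Both theorems follow from Theorem \ref{spec}. \qed

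\subsection{Proof of Theorem \ref{C}}
We may assume that $q$ is large. Let $L=q^{1/(16B)}$. The operator $T_{\fl}$ acts on $\varphi_\pi$ by the complete symmetric polynomial of degree $j$ in the Satake parameters of $\pi_{\fl}$. The product of these parameters has absolute value $1$, and it is a polynomial without constant term in the complete symmetric polynomials of degrees $1,\dots,n+1$. So one of the latter is $\gg1$.

We can thus choose $j$ and the $x_{\fl}$ so that $\sum x_{\fl}T_{\fl}$ acts on $\varphi_\pi$ by a scalar $\gg L/\log L$. The function $\Psi$ attached to $f_i^\sharp$ is supported on $|\det g|\asymp L^{-j}/X$. As in \S\ref{bessel}, we obtain
\[
L^2|\cP_X(\varphi_\pi)|^2\lle J(f_1^\sharp,X)+J(f_2^\sharp,X).
\]
For $q^{n-1/8}\leq X\leq q^{n+1/8}$, Theorem \ref{joint} then gives
\[
|\cP_X(\varphi_\pi)|^2\lle q^n\big(L^{2\theta_n-1}+q^{-\frac1{16}}\big).
\]
For all $X$, moving the contour in Lemma \ref{unfold} to $\Re s=1/2$ and using \S\ref{conv} gives $\cP_X(\varphi_\pi)\lle X^{1/2}$.

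Apply Lemma \ref{afe}, where $Y_\pi\asymp q^n$. The $X$ outside the interval above contribute $\lle q^{n/2-1/16}$. Since $\theta_n<1/2$, the theorem follows. \qed

\subsection{Proof of the Corollaries}
For Corollary \ref{cor1}, let $k=(n+1)/m$ and let $\pi$ be the isobaric sum of $k$ copies of $\tau$. Then $M=Q^k$ and $L(s,\pi\times\sigma)=L(s,\tau\times\sigma)^k$. Take $k$-th roots in \eqref{1.2}.

For Corollary \ref{cor2}, we may assume that $q>1$. Write $q=q_1q_2$ with
\[
q^{\frac n{2n+1}-\rho}\leq q_1\leq q^{\frac n{2n+1}},
\]
and factor $\chi=\chi_1\chi_2$ accordingly. The conductors of $\pi\otimes\chi_1$ and $\sigma\otimes\chi_2$ are coprime and have sizes $\asymp q_1^{n+1}$ and $\asymp q_2^n$, with $q_2>1$. Theorem \ref{B} gives
\[
L(1/2,\pi\times\sigma\otimes\chi)\ll_{\pi,\sigma}q^{\frac{n^2(n+1)}{4n+2}+\frac{n^2\rho}2+\eps},
\]
which implies the first bound. For the second, take $\pi=\mathbf{1}\boxplus\dots\boxplus\mathbf{1}$ and extract an $(n+1)$-th root. \qed

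\end{document}
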